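\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{\bf Weyl's Law with Surface-Order Remainder\\ for Elasticity, Maxwell and Stokes Systems\\ in Lipschitz Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
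\maketitle

\begin{abstract}
We study the eigenvalue counting function of self-adjoint elliptic systems of order $2m$ with constant coefficients in a bounded Lipschitz domain of $\R^d$. We prove Weyl's law with remainder $O(\lambda^{(d-1)/2m})$, with no logarithmic factor, for every coercive variational boundary condition and with no assumption on the multiplicities of the symbol. This includes anisotropic elasticity with clamped, free or mixed boundary. The same remainder is obtained for the electromagnetic cavity and for the Stokes operator. The proof rests on an eigenvalue estimate for truncated Wiener--Hopf operators with matrix symbols and on a Rellich-type estimate for translations of vector fields.
\end{abstract}

\section{Introduction}

The subject of this paper is the remainder in Weyl's law for elliptic systems in a bounded Lipschitz domain. We show that it is at most a constant times the area of the boundary, measured in wavelengths. The result applies to the elastic body and to the electromagnetic cavity, the two systems considered by Weyl \cite{Weyl-1912,Weyl-1915}, and to the Stokes system.

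Let $\Omega\subset\R^d$, $d\ge2$, be a bounded Lipschitz domain. For $u\in H^m(\Omega;\C^\ell)$ set
\begin{equation}\label{form}
h[u]=\sum_{|\alpha|=|\beta|=m}\int_\Omega A_{\alpha\beta}\,\partial^\beta u\cdot\overline{\partial^\alpha u}\,dx .
\end{equation}
Here the $A_{\alpha\beta}=A_{\beta\alpha}^*$ are constant $\ell\times\ell$ matrices, and
\begin{equation}\label{symbol}
P(\xi)=\sum_{|\alpha|=|\beta|=m}A_{\alpha\beta}\,\xi^{\alpha+\beta}>0\qquad\text{for }\xi\in\R^d\setminus\{0\}.
\end{equation}
The boundary condition is given by a closed subspace $\cV$ with $H^m_0(\Omega;\C^\ell)\subset\cV\subset H^m(\Omega;\C^\ell)$. We assume only that the form is coercive on it:
\begin{equation}\label{coercive}
h[u]\ge c\,\|u\|_{H^m(\Omega)}^2-C\,\|u\|^2_{L^2(\Omega)}\qquad\text{for }u\in\cV .
\end{equation}
Our main result reads as follows.

\begin{theorem}\label{main-1}
Suppose that \eqref{symbol} and \eqref{coercive} hold, and let $H$ be the self-adjoint operator in $L^2(\Omega;\C^\ell)$ defined by the form \eqref{form} on $\cV$. Then, as $\lambda\to\infty$,
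\begin{equation}\label{Weyl}
N(\lambda;H)=c_P\,|\Omega|\,\lambda^{d/2m}+O\big(\lambda^{(d-1)/2m}\big),
\qquad c_P=\frac1{(2\pi)^d}\int_{\R^d}n_-\big(P(\xi)-I\big)\,d\xi .
\end{equation}
\end{theorem}

Here $N(\lambda;H)$ is the number of eigenvalues of $H$ below $\lambda$, and $n_-(A)$ is the number of negative eigenvalues of a self-adjoint matrix or operator $A$. Multiplicities are counted.

Write $e(u)=\frac12(\nabla u+(\nabla u)^T)$, and let $\mathsf C$ be a constant elasticity tensor that is positive on symmetric matrices. By Korn's second inequality the energy $\int_\Omega \mathsf C e(u):\overline{e(u)}$ is coercive on all of $H^1(\Omega;\C^d)$. Theorem \ref{main-1} therefore applies to any homogeneous anisotropic body that is clamped on an arbitrary part of its boundary and free on the rest. Composite bodies are treated in Remark \ref{composite}. The exponent in \eqref{Weyl} cannot be lowered in general, because the second term of the asymptotics, when it exists, has this order \cite{SV}.

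The next two problems have a divergence constraint. In the first, the eigenfields need not belong to $H^1(\Omega)$.

\begin{theorem}\label{main-2}
Let $d=3$, and let $\varepsilon,\mu$ be constant real positive definite symmetric matrices. Let $N_M(\lambda)$ be the counting function of the problem
\[
\curl\mu^{-1}\curl u=\lambda\varepsilon u,\qquad \dv(\varepsilon u)=0,\qquad u\in H_0(\curl;\Omega).
\]
Then $N_M(\lambda)=c_M|\Omega|\lambda^{3/2}+O(\lambda)$. Here $(2\pi)^3c_M$ is the integral over $\xi\in\R^3$ of the number of eigenvalues in $(0,1)$ of the map $v\mapsto-\varepsilon^{-1}\big(\xi\times\mu^{-1}(\xi\times v)\big)$. In particular, $c_M=1/(3\pi^2)$ when $\varepsilon=\mu=I$.
\end{theorem}

\begin{theorem}\label{main-3}
Let $\cV$ be a closed subspace with $H^1_0(\Omega;\C^d)\subset\cV\subset H^1(\Omega;\C^d)$. Let $S$ be the Stokes operator defined by the form $2\int_\Omega|e(u)|^2$ on $\{u\in\cV:\dv u=0\}$. Then
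\[
N(\lambda;S)=(d-1)\frac{\omega_d}{(2\pi)^d}\,|\Omega|\,\lambda^{d/2}+O\big(\lambda^{(d-1)/2}\big),
\]
where $\omega_d$ is the volume of the unit ball.
\end{theorem}

Remainder estimates in Weyl's law have a long history. For the Laplacian, Courant \cite{Courant} obtained $O(\lambda^{(d-1)/2}\log\lambda)$ by Dirichlet--Neumann bracketing. That method extends to Lipschitz and rougher domains and to more general variational problems; see M\'etivier \cite{Metivier-77} and Netrusov and Safarov \cite{NS}. The logarithm was removed for smooth boundaries by Seeley \cite{Seeley} and Pham The Lai \cite{Pham}. For higher order operators and systems in smooth domains we refer to \cite{SV,Ivrii-book}. Ivrii \cite{Ivrii-03} weakened the smoothness assumptions considerably, but his conditions exclude general Lipschitz boundaries. On Lipschitz domains Frank and Larson \cite{FL} proved two-term asymptotics for Riesz means of the Laplacian of every positive order. For the Stokes and Maxwell systems in Lipschitz domains, the leading term is due to M\'etivier \cite{Metivier-78} and to Birman and Solomyak \cite{BS}, respectively; see also \cite{Filonov}. To our knowledge, the literature contains no remainder of surface order in general Lipschitz domains for elasticity, for Maxwell's equations or for the Stokes system.

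There are two difficulties. A Lipschitz boundary may be rough at every scale, so there is no law of reflection to work with. Moreover, the eigenvalues of $P(\xi)$ may cross, as they do in crystals, so the system cannot be diagonalized smoothly. We avoid both by proving an estimate that holds in every bounded open set and makes no use of individual eigenvalue branches.

Let $D=-i\nabla$. For a bounded open set $G$ with indicator function $\chi$, let $T(a)=\chi\,a(D)\,\chi$, acting in $L^2(G;\C^\ell)$, and put
\begin{equation}\label{weight}
w(x)=\big(1+\dist(x,\partial G)\big)^{-d},\qquad \sigma=\int_{\R^d}w^2\,dx .
\end{equation}
We use Ivrii's notion of microhyperbolicity \cite{Ivrii-book}. A Hermitian matrix function $a$ is \emph{microhyperbolic} if for each $\xi$ there is $e\in\R^d$ such that the form of $\partial_ea(\xi)=e\cdot\nabla a(\xi)$ is positive definite on $\ker a(\xi)$.

\begin{theorem}\label{main-4}
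Let $a$ be a smooth, Hermitian, microhyperbolic matrix function on $\R^d$ that equals a positive constant multiple of $I$ outside a compact set. Then for every bounded open set $G$,
\begin{equation}\label{WH}
\Big|\,n_-\big(T(a)\big)-\frac{|G|}{(2\pi)^d}\int_{\R^d}n_-\big(a(\xi)\big)\,d\xi\,\Big|\le C\sigma ,
\end{equation}
where $C$ depends only on $a$.
\end{theorem}

We now describe the proof. It works with the phase $\Im\log\det T(a+i\phi+i\eta)$, where $\phi(\xi)\ge0$ is an artificial damping and $\eta>0$. When $\phi=0$ and $\eta\to0$, the phase counts negative eigenvalues. There are five steps.

Step 1. Perturbations concentrated near $\partial G$ change the phase by $O(\sigma)$, uniformly in $\eta$. This is proved in Section 3.

Step 2. Suppose that $\phi$ is positive outside a small set. Translating the symbol does not change the determinant, while a small imaginary translation makes the symbol uniformly dissipative. This determines the phase up to $O(\sigma)$; see Lemma \ref{local}.

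Step 3. A rotation in a doubled system gives an inclusion--exclusion formula for two dampings with disjoint supports. Finitely many applications of it remove the damping and prove Theorem \ref{main-4}. This is done in Section 4.

Step 4. In Section 5 we rescale so that $\lambda=1$ and compare the resolvent of $H$ with $T((I+P)^{-1})$. The boundary condition enters only through an estimate for translations of functions in the form domain.

Step 5. That estimate is verified in Section 6. For Maxwell fields it comes from a difference version of the Rellich identity. The divergence constraints are removed in Section 7.

Constants $C,c>0$ may change from line to line. In Sections 2--4 they depend on the symbols involved, but never on $G$ or $\eta$. We write $\|\cdot\|$ for the $L^2$ norm and the operator norm, and $\|\cdot\|_1$ for the trace norm. Functions on a subset of $\R^d$ are extended by zero.

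\section{Preliminaries}

Let $\cA$ be the algebra of smooth matrix functions on $\R^d$ that are constant outside a compact set. We regard its elements as functions on the compact space $\widehat\R^d=\R^d\cup\{\infty\}$. Throughout Sections 2--4, $G$ is a nonempty bounded open set and $a\in\cA$ is as in Theorem \ref{main-4}.

If $K=wMw$ with $M$ of trace class, we put $\|K\|_*=\|M\|_1$. Since $0<w\le1$,
\begin{equation}\label{module}
\|K\|_1\le\|K\|_*,\qquad \|AKB\|_*\le\|w^{-1}Aw\|\,\|K\|_*\,\|wBw^{-1}\| .
\end{equation}

\begin{lemma}\label{basic}
Let $b\in\cA$ and $\psi\in C_0^\infty(\R^d)$, and let $g$ be a bounded integrable matrix function. Then
\begin{align}
&\|w^jb(D)w^{-j}\|\le C\qquad\text{for }|j|\le2,\label{b-1}\\
&\|w\,g(D)\,w\|_1\le C\sigma\int_{\R^d}|g|\,d\xi,\label{b-2}\\
&\|[\chi,b(D)]\|_*+\|\psi(D)w^4\psi(D)\|_*\le C\sigma .\label{b-3}
\end{align}
The constant in \eqref{b-2} does not depend on $g$. The other constants are uniform for $b$ in a bounded subset of a finite-dimensional subspace of $\cA$.
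\end{lemma}

\begin{proof}
We may assume that $b(\infty)=0$. Then $b(D)$ is convolution with a Schwartz function $\check b$. Estimate \eqref{b-1} follows from Young's inequality, because $w(x)\le(1+|x-y|)^dw(y)$. For \eqref{b-2}, write $g=g_1g_2$ with $|g_1|,|g_2|\le|g|^{1/2}$, and compute the Hilbert--Schmidt norms of $wg_1(D)$ and $g_2(D)w$.

If $\chi(x)\ne\chi(y)$, then $x$ and $y$ both lie within distance $|x-y|$ of $\partial G$. Hence the kernels of
\[
w^{-1}[\chi,b(D)]\,w^{-2}\qquad\text{and}\qquad w^2b(D)\,w^{-1}
\]
are bounded by $w(x)(1+|x-y|)^{4d}|\check b(x-y)|$. These operators and their adjoints therefore have Hilbert--Schmidt norm at most $C\sigma^{1/2}$. Taking $b=\psi$ and $b=\overline\psi$ gives the bound for the second term in \eqref{b-3}. For the first term, choose a scalar $\beta\in C_0^\infty$ with $b=b\beta$. Then
\[
w^{-1}[\chi,b(D)]w^{-1}=\big(w^{-1}[\chi,b(D)]w^{-2}\big)\big(w^2\beta(D)w^{-1}\big)+\big(w^{-1}b(D)w^2\big)\big(w^{-2}[\chi,\beta(D)]w^{-1}\big),
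\]
and all four factors are of the type just estimated. The uniformity follows by linearity.
\end{proof}

Since $\chi b(D)(1-\chi)=\chi[\chi,b(D)]$, Lemma \ref{basic} gives, for $b,b'\in\cA$,
\begin{equation}\label{Hankel}
\|\chi b(D)(1-\chi)\|_*+\|(1-\chi)b(D)\chi\|_*+\|T(b)T(b')-T(bb')\|_*\le C\sigma .
\end{equation}

We call a bounded operator $A$ \emph{strictly dissipative} if $\Im A=(A-A^*)/2i\ge\gamma$ for some $\gamma>0$. In that case $\|A^{-1}\|\le1/\gamma$, and $\log A$ is defined by the Riesz calculus, with the argument taken in $(0,\pi)$. If $A$ and $B$ are strictly dissipative and $K=A-B$ is of trace class, so is $\log A-\log B$. We set
\[
\Phi(A,B)=\Im\tr(\log A-\log B).
\]
The operator $B+tK$ is strictly dissipative for $0\le t\le1$. Thus the eigenvalues $z_j$ of $B^{-1}K$ avoid $(-\infty,-1]$, and by Lidskii's theorem
\begin{equation}\label{phase}
\Phi(A,B)=\Im\int_0^1\tr\big((B+tK)^{-1}K\big)\,dt=\sum_j\arg(1+z_j),
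\end{equation}
with arguments in $(-\pi,\pi)$. Lidskii's theorem, and the inequalities of Weyl and Ky Fan for singular values $s_j$ used below, can be found in \cite{Simon}.

We finish this section with the deformation on which the proof is based. Call an open set $O\subset\widehat\R^d$ a \emph{patch} if there are $e\in\R^d$, a constant Hermitian matrix $J$ and $c>0$ such that
\begin{equation}\label{patch}
\cD a\ge c\quad\text{on }O,\qquad\text{where}\quad \cD b=\partial_eb+Jb+bJ .
\end{equation}
Every $\xi_0\in\widehat\R^d$ lies in a patch. To see this, choose $e$ by microhyperbolicity, with $e=0$ if $a(\xi_0)$ is invertible, and let $J=ta(\xi_0)$. Then $\cD a(\xi_0)=\partial_ea(\xi_0)+2ta(\xi_0)^2$ is positive definite for large $t$.

A \emph{damping} is a scalar function $\phi\in\cA$ with $\phi\ge0$. Given a damping and a patch, we write
\begin{equation}\label{deform}
b=a+i\phi+i\eta,\qquad b_s=b+is\,\cD b-\frac{s^2}2\,\cD^2b,\qquad 0<\eta\le1 .
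\end{equation}
For $J=0$ this is the usual almost analytic substitute for $b(\xi+ise)$. Direct computation gives
\begin{equation}\label{flow}
\partial_sb_s=i\,\cD b_s+\frac{is^2}2\,\cD^3b .
\end{equation}

\begin{lemma}\label{positive}
Let $O$ be a patch and $\phi$ a damping. There are $s_0,c\in(0,1]$ such that $\Im b_s\ge\eta+cs$ on $O$ for $0\le s\le s_0$. If $\phi>0$ on $\widehat\R^d\setminus O$, they can be chosen so that the inequality holds on all of $\widehat\R^d$.
\end{lemma}

\begin{proof}
Since $\cD$ preserves Hermitian matrix functions, $\Im b_s=\phi+\eta+s\,\cD a+O(s^2)$, uniformly in $\xi$ and $\eta$. On $O$ we use \eqref{patch}. For the second assertion, note that $\phi$ has a positive lower bound on the compact set $\widehat\R^d\setminus O$.
\end{proof}

\section{Perturbations near the boundary}

The integral of $|b^{-1}|$ over a ball may grow like $\log(1/\eta)$. Estimate \eqref{b-2} alone would therefore lose a logarithm. In place of the trace norm we use
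\[
\Lambda(X)=\sum_j\log\big(1+s_j(X)^2\big).
\]
From $s_{2j-1}(X+Y)\le s_j(X)+s_j(Y)$ and $1+(x+y)^2\le(1+x^2)^2(1+y^2)^2$ we obtain
\begin{equation}\label{quasi}
\Lambda(X+Y)\le4\Lambda(X)+4\Lambda(Y).
\end{equation}
The next lemma is a relative of the weak-type estimate for triangular truncation due to Matsaev, Gohberg and Krein \cite{GK}.

\begin{lemma}\label{resolvent}
Let $\phi$ be a damping and $b=a+i\phi+i\eta$. Then $w\,b(D)^{-1}w=X+Y$, where $\Lambda(X)\le C\sigma$ and $\|Y\|\le C$.
\end{lemma}

\begin{proof}
Choose a finite partition of unity $1=\rho_0+\sum_{j\ge1}\rho_j$ by smooth nonnegative functions. We require that $a=a(\infty)$ on $\supp\rho_0$, and that each $\rho_j$ with $j\ge1$ belong to $C_0^\infty(\R^d)$ and be supported in a patch. Since $\rho_0b^{-1}$ is uniformly bounded, we may take $Y=w(\rho_0b^{-1})(D)w$. By \eqref{quasi} it remains to prove that
\[
\Lambda\big(w(\rho b^{-1})(D)w\big)\le C\sigma
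\]
when $0\le\rho\in C_0^\infty(\R^d)$ is supported in a single patch.

With the data $e,J$ of this patch, define for $0\le s\le s_0$
\[
g_s=(\rho+is\,\partial_e\rho)\,e^{isJ}\,b_s^{-1}\,e^{isJ},\qquad X_s=w\,g_s(D)\,w .
\]
On $\supp\rho$, Lemma \ref{positive} gives $|b_s^{-1}|\le1/(\eta+cs)$ and $\Im b_s^{-1}\le0$. Therefore $|g_s-\rho b_s^{-1}|\le C_1$, and so $\Im g_s\le C_1$, for some $C_1\ge1$. By \eqref{flow},
\[
(\partial_s-i\partial_e)\,b_s^{-1}=-i\big(Jb_s^{-1}+b_s^{-1}J\big)-\frac{is^2}2\,b_s^{-1}(\cD^3b)\,b_s^{-1}.
\]
The first term on the right is cancelled by the derivatives of the two factors $e^{isJ}$, and the second is uniformly bounded. Also $(\partial_s-i\partial_e)(\rho+is\partial_e\rho)=s\,\partial_e^2\rho$. It follows that
\begin{equation}\label{dbar}
|(\partial_s-i\partial_e)g_s|\le C,\qquad \supp g_s\subset\supp\rho .
\end{equation}

Put $\kappa=1/(2C_1)$. Then $\Re(I+i\kappa X_s)\ge\frac12$, so $\|(I+i\kappa X_s)^{-1}\|\le2$. Replacing $g_s(\xi)$ by $g_s(\xi+te)$ with $t\in\R$ conjugates $X_s$ by the unitary operator of multiplication by $\exp(it\,e\cdot x)$. This leaves $\det(I+i\kappa X_s)$ unchanged. Differentiating at $t=0$, we find
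\[
\tr\big((I+i\kappa X_s)^{-1}w(\partial_eg_s)(D)w\big)=0 .
\]
Consequently, by \eqref{b-2} and \eqref{dbar},
\[
\Big|\frac d{ds}\log|\det(I+i\kappa X_s)|\Big|\le2\kappa\,\big\|w\big((\partial_s-i\partial_e)g_s\big)(D)\,w\big\|_1\le C\sigma .
\]
The symbol $g_{s_0}$ is uniformly bounded, so $\log|\det(I+i\kappa X_{s_0})|\le\kappa\|X_{s_0}\|_1\le C\sigma$. Hence $\log|\det(I+i\kappa X_0)|\le C\sigma$.

Finally, $\Im X_0\le0$, and therefore
\[
|\det(I+i\kappa X_0)|^2=\det\big(I+\kappa^2X_0^*X_0-2\kappa\Im X_0\big)\ge\det\big(I+\kappa^2X_0^*X_0\big).
\]
Thus $\Lambda(X_0)\le\kappa^{-2}\Lambda(\kappa X_0)\le C\sigma$.
\end{proof}

\begin{theorem}\label{stability}
Let $b=a+i\phi+i\eta$, or let $b$ be a direct sum of two symbols of this form. Let $K$ be an operator in $L^2(G)$ such that $\|K\|_*\le C_0\sigma$ and $T(b)+K$ is strictly dissipative. Then
\[
\big|\Phi\big(T(b)+K,\,T(b)\big)\big|\le C(1+C_0)\,\sigma .
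\]
\end{theorem}

\begin{proof}
We begin in the whole space, with $B=b(D)$. Suppose that $K'=wMw$ with $M$ of trace class, and that $B+K'$ is strictly dissipative. Lemma \ref{resolvent} extends at once to direct sums. The nonzero eigenvalues $z_j$ of $B^{-1}K'$ are those of $Z=(X+Y)M$. We have $|\arg(1+z)|\le C\log(1+|z|)$ for $z\notin(-\infty,-1]$. Hence \eqref{phase} and Weyl's inequality give
\[
|\Phi(B+K',B)|\le C\sum_j\log(1+|z_j|)\le C\sum_j\log\big(1+s_j(Z)\big).
\]
By Ky Fan's inequalities, $s_{3j-2}(Z)\le s_j(X)s_j(M)+\|Y\|s_j(M)$. For $x,y\ge0$,
\[
2\log(1+xy)\le\log(1+x^2)+\log(1+y^2)\le\log(1+x^2)+y .
\]
Therefore
\begin{equation}\label{whole}
|\Phi(B+K',B)|\le C\Lambda(X)+C(1+\|Y\|)\|M\|_1\le C\big(\sigma+\|K'\|_*\big).
\end{equation}

Now let $B_1=\chi B\chi+(1-\chi)B(1-\chi)$, and extend $K$ by zero to $L^2(\R^d)$. Both $B_1$ and $B_1+K$ are strictly dissipative, and $\|B_1-B\|_*\le C\sigma$ by \eqref{Hankel}. These two operators are block diagonal and agree on $L^2(\R^d\setminus G)$. Thus
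\[
\Phi\big(T(b)+K,T(b)\big)=\Phi(B_1+K,B)-\Phi(B_1,B),
\]
and we apply \eqref{whole} to each term.
\end{proof}

\section{Eigenvalues of truncated Wiener--Hopf operators}

Let $\cB$ be the Banach algebra of operators in $L^2(G;\C^\ell)$ of the form $A_0+K$, where $A_0$ is a constant matrix and $K$ is of trace class. The decomposition is unique, and $\cB$ contains the inverse of each of its elements that is invertible as an operator. The functional $\tau(A_0+K)=\tr K$ satisfies $\tau(AB)=\tau(BA)$. For $b\in\cA$ we have $T(b)\in\cB$ and
\begin{equation}\label{tau}
\tau\big(T(b)\big)=\frac{|G|}{(2\pi)^d}\int_{\R^d}\tr\big(b(\xi)-b(\infty)\big)\,d\xi .
\end{equation}
If $b\in\cA$ and $\Im b\ge\gamma>0$, we define the error in Szeg\H{o}'s formula by
\[
F(b)=\tau\big(\log T(b)\big)-\tau\big(T(\log b)\big).
\]
By cyclicity of $\tau$ and of the matrix trace, its derivative in the direction $q\in\cA$ is
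\[
F'(b)q=\tau\big(T(b)^{-1}T(q)-T(b^{-1}q)\big)=\tr\big(T(b)^{-1}\,\chi b(D)(1-\chi)\,(b^{-1}q)(D)\,\chi\big).
\]
This expression is complex linear in $q$, and
\begin{equation}\label{derivative}
|F'(b)q|\le\gamma^{-2}\,\|\chi b(D)(1-\chi)\|_1\,\sup|q| .
\end{equation}

We also have
\begin{equation}\label{Ward}
F'(b)\,\cD b=0\qquad\text{for all }e\text{ and }J .
\end{equation}
Indeed, translating $b$ replaces $T(b)$ by a unitarily equivalent operator with the same constant part. It thus leaves $F(b)$ unchanged, and $F'(b)\partial_eb=0$. Moreover, $T(Jb+bJ)=JT(b)+T(b)J$, so $F'(b)(Jb+bJ)=0$ by cyclicity.

\begin{lemma}\label{local}
Suppose that the zero set of the damping $\phi$ in $\widehat\R^d$ is contained in a patch. Then $|F(a+i\phi+i\eta)|\le C\sigma$.
\end{lemma}

\begin{proof}
Let $b_s$ be as in \eqref{deform}. By Lemma \ref{positive}, $\Im b_s\ge\eta+cs$ everywhere. The symbols $b_s$ lie in a bounded subset of a finite-dimensional space, so \eqref{Hankel} holds for them uniformly. It follows from \eqref{flow}, \eqref{Ward} and \eqref{derivative} that
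\[
\Big|\frac d{ds}F(b_s)\Big|=\frac{s^2}2\,\big|F'(b_s)\,\cD^3b\big|\le\frac{Cs^2\sigma}{(\eta+cs)^2}\le C\sigma .
\]
Next join $b_{s_0}$ to the constant symbol $iI$ by a segment. Along it the imaginary part is at least $cs_0$, so by \eqref{derivative} the function $F$ changes by at most $C\sigma$. Since $F(iI)=0$, the lemma follows.
\end{proof}

For a damping $\phi$, write $f(\phi)=\Im F(a+i\phi+i\eta)$.

\begin{lemma}\label{gluing}
Let $\phi,\phi_1,\phi_2$ be dampings, and suppose that $\phi_1$ and $\phi_2$ have disjoint supports in $\widehat\R^d$. Then
\[
\big|f(\phi)+f(\phi+\phi_1+\phi_2)-f(\phi+\phi_1)-f(\phi+\phi_2)\big|\le C\sigma .
\]
\end{lemma}

\begin{proof}
Let $b=a+i\phi+i\eta$, and consider the $2\ell\times2\ell$ symbols
\[
p=\begin{pmatrix}b+i\phi_1&0\\0&b+i\phi_2\end{pmatrix},\qquad
p'=\begin{pmatrix}b&0\\0&b+i\phi_1+i\phi_2\end{pmatrix}.
\]
Since $F$ is additive under direct sums, we must show that $|\Im F(p)-\Im F(p')|\le C\sigma$.

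Choose a real scalar $\theta\in\cA$ with $\theta=\pi/2$ on $\supp\phi_1$ and $\theta=0$ on $\supp\phi_2$. Put
\[
\Theta=\theta\begin{pmatrix}0&-I\\I&0\end{pmatrix},\qquad v=e^{\Theta},\qquad U=e^{T(\Theta)}.
\]
Then $v^*pv=p'$. Indeed, conjugation by $v$ exchanges the diagonal blocks on $\supp\phi_1$ and fixes them on $\supp\phi_2$. Elsewhere the two blocks are equal, and $v$ commutes with $p$.

The operator $U$ is unitary and belongs to $\cB$. By Duhamel's formula,
\[
T(v)-U=\int_0^1e^{(1-t)T(\Theta)}\,\chi\Theta(D)(1-\chi)\,e^{t\Theta(D)}\chi\,dt .
\]
By \eqref{b-1}, both exponentials remain uniformly bounded after conjugation by $w^{\pm1}$. Hence \eqref{module} and \eqref{Hankel} give $\|T(v)-U\|_*\le C\sigma$. Using them once more, we obtain
\[
\|U^*T(p)U-T(p')\|_*\le C\sigma .
\]
The operator $U^*T(p)U$ is strictly dissipative, and $\tau(\log(U^*T(p)U))=\tau(\log T(p))$. By \eqref{tau}, $\tau(T(\log p))=\tau(T(\log p'))$. Therefore
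\[
\Im F(p)-\Im F(p')=\Phi\big(U^*T(p)U,\,T(p')\big),
\]
and Theorem \ref{stability} completes the proof.
\end{proof}

We can now prove Theorem \ref{main-4}, in a slightly stronger form.

\begin{theorem}\label{WH-K}
Let $K$ be a self-adjoint operator in $L^2(G;\C^\ell)$ with $\|K\|_*\le C_0\sigma$. Then \eqref{WH} holds with $T(a)+K$ in place of $T(a)$, and with $C$ depending only on $a$ and $C_0$.
\end{theorem}

\begin{proof}
Cover $\widehat\R^d$ by patches $O_1,\dots,O_n$, and let $Z(\phi)\subset\widehat\R^d$ denote the zero set of $\phi$. We prove by induction on $j$ that
\begin{equation}\label{induction}
Z(\phi)\subset O_1\cup\dots\cup O_j\quad\Longrightarrow\quad|f(\phi)|\le C_\phi\,\sigma ,
\end{equation}
with $C_\phi$ independent of $G$ and $\eta$. The case $j=1$ is Lemma \ref{local}.

Let $j\ge2$ and $O'=O_1\cup\dots\cup O_{j-1}$. The compact sets $Z(\phi)\setminus O_j$ and $Z(\phi)\setminus O'$ are disjoint. Choose dampings $\phi_1,\phi_2$ with disjoint supports that are positive on the first and on the second set, respectively. Then $Z(\phi+\phi_1)$ and $Z(\phi+\phi_1+\phi_2)$ lie in $O_j$, while $Z(\phi+\phi_2)\subset O'$. Lemmas \ref{local} and \ref{gluing} and the induction hypothesis now give \eqref{induction}.

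Taking $j=n$ and $\phi=0$, we get $|\Im F(a+i\eta)|\le C\sigma$. Let $A=T(a)+K$. By Theorem \ref{stability},
\begin{equation}\label{eta}
\big|\Im\tau\big(\log(A+i\eta)\big)-\Im\tau\big(T(\log(a+i\eta))\big)\big|\le C\sigma .
\end{equation}
We let $\eta\to0$ with $G$ fixed. Write $a(\infty)=\alpha I$, where $\alpha>0$. The eigenvalues $t_j$ of $A$ satisfy $\sum|t_j-\alpha|<\infty$. By dominated convergence,
\[
\Im\tau\big(\log(A+i\eta)\big)=\sum_j\big(\arg(t_j+i\eta)-\arg(\alpha+i\eta)\big)\longrightarrow\pi\,n_-(A)+\frac\pi2\dim\ker A .
\]
The set $\{\det a=0\}$ has measure zero. Indeed, along a segment in a patch the matrix $e^{tJ}a(\xi+te)e^{tJ}$ is strictly increasing in $t$, so it is singular for at most $\ell$ values of $t$. By \eqref{tau}, the second term in \eqref{eta} therefore tends to $\pi W$, where $W=(2\pi)^{-d}|G|\int n_-(a)$. Thus
\begin{equation}\label{half}
\big|n_-(A)+\tfrac12\dim\ker A-W\big|\le C\sigma .
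\end{equation}
In particular, $n_-(A)\le W+C\sigma$.

For the lower bound, choose an injective $K_0\ge0$ in $L^2(G;\C^\ell)$ with $\|K_0\|_*\le\sigma$. By the min-max principle and by \eqref{half} for $A+K_0$,
\[
n_-(A)\ge n_-(A+K_0)+\dim\ker(A+K_0)\ge W-C\sigma .\qedhere
\]
\end{proof}

\section{General boundary conditions}

Let $\Omega$ be a bounded Lipschitz domain, and let $P$ be as in \eqref{symbol}. Let $H$ be a self-adjoint operator, bounded from below, in a closed subspace $\cH$ of $L^2(\Omega;\C^\ell)$. We denote its quadratic form by $h$ and impose two conditions.

\begin{itemize}
\item[(A)] For every $\varphi\in C_0^\infty(\Omega;\C^\ell)$, the function $u=\Delta\varphi$ is in the domain of $H$, and $Hu=P(D)u$.
\item[(B)] For all sufficiently large $k$, all $y\in\R^d$ and all $u$ in the form domain,
\[
\|u(\cdot+y)-u\|_{L^2(\R^d)}^2\le C\,k|y|\,\big(\|u\|^2+k^{-2m}h[u]\big).
\]
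\end{itemize}

The Laplacian in (A) leaves room for divergence constraints. Condition (B) and the Kolmogorov--Riesz criterion show that $H$ has compact resolvent.

\begin{theorem}\label{abstract}
Under conditions {\rm(A)} and {\rm(B)}, the asymptotic formula \eqref{Weyl} holds.
\end{theorem}

Let $\lambda=k^{2m}$ be large, and let $G=k\Omega$. In this section constants do not depend on $k$. The $t$-neighborhood of $\partial G$ has measure at most $C(k^{d-1}t+t^d)$, and $|G|\le Ck^d$. Hence
\begin{equation}\label{layer}
\sigma\le Ck^{d-1},\qquad\big|\{x\in G:\dist(x,\partial G)\le t\}\big|\le Ck^{d-1}t\quad\text{for all }t>0 .
\end{equation}

Transfer $k^{-2m}H$ to $G$ by the unitary dilation, and call the result $H_k$. It still satisfies (A), and $H_k\ge-\frac12$ for large $k$. Let $R=(I+H_k)^{-1}$, extended by zero on the orthogonal complement of the dilated space $\cH$. Then $0\le R\le2$ and
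\begin{equation}\label{count}
N(\lambda;H)=n_-(I-2R).
\end{equation}
Put
\[
r=(I+P)^{-1},\qquad K=R-T(r),\qquad Q(\xi)=|\xi|^2\big(I+P(\xi)\big),
\]
and let $\Pi$ be the orthogonal projection of $L^2(G;\C^\ell)$ onto the orthogonal complement of $Q(D)C_0^\infty(G;\C^\ell)$. By (A), both $R$ and $T(r)$ send $Q(D)\varphi$ to $-\Delta\varphi$. Since $K$ is self-adjoint,
\begin{equation}\label{PKP}
K=\Pi K\Pi .
\end{equation}

For $t>0$ choose a smooth function $\zeta_t$ that equals $1$ near $\partial G$, is supported within distance $t$ of $\partial G$, and satisfies $|\partial^\alpha\zeta_t|\le C_\alpha t^{-|\alpha|}$. If $g$ is smooth on $\R^d$, then $\chi(1-\zeta_t)g\in C_0^\infty(G)$. Therefore
\begin{equation}\label{cut}
\|\Pi\chi Q(D)g\|=\|\Pi\chi Q(D)(\zeta_tg)\|\le\|Q(D)(\zeta_tg)\|_{L^2(G)} .
\end{equation}

\begin{lemma}\label{localization}
Let $\psi\in C_0^\infty(\R^d\setminus\{0\})$. Then for $u\in L^2(G;\C^\ell)$,
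\[
\|\Pi u\|^2\le C_\psi\big(\|(1-\psi(D))u\|^2+\|w^2\psi(D)u\|^2\big).
\]
\end{lemma}

\begin{proof}
Apply \eqref{cut} with $t=1$ and $g=(\psi Q^{-1})(D)u$. Since $w\ge2^{-d}$ on $\supp\zeta_1$, estimate \eqref{b-1} gives
\[
\|\Pi\chi\psi(D)u\|\le C\sum_{|\alpha|\le2m+2}\|w^2\partial^\alpha g\|\le C\|w^2u\| .
\]
Hence $\|\Pi u\|\le\|(1-\psi(D))u\|+C\|w^2u\|$. It remains to note that $\|w^2u\|\le\|w^2\psi(D)u\|+\|(1-\psi(D))u\|$.
\end{proof}

\begin{lemma}\label{rank}
For each $\kappa>0$, the compact operator $K$ has at most $C_\kappa k^{d-1}$ eigenvalues outside $[-\kappa,\kappa]$.
\end{lemma}

\begin{proof}
Let $\rho\ge1$, and let $E$ be the Fourier projection onto $\{|\xi|\le\rho\}$. If $u=R^{1/2}v$, the rescaled form of (B) gives $\|u(\cdot+y)-u\|^2\le C|y|\,\|v\|^2$. We average over $|y|\le1/\rho$ and use Plancherel's theorem. This yields $\|(I-E)R^{1/2}\|^2\le C/\rho$. Passing to the adjoint, we obtain
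\[
0\le R\le4\chi E\chi+C/\rho .
\]
The same inequalities hold for $T(r)$, because $0\le r\le I$ and $|r(\xi)|\le C|\xi|^{-2m}$. By \eqref{PKP},
\begin{equation}\label{K-bound}
\pm K\le4\,\Pi\chi E\chi\Pi+C/\rho .
\end{equation}

Next let $0<|\xi|\le\rho$, and let $z\in\C^\ell$ be a unit vector. Apply \eqref{cut} with $t=1/|\xi|$ and $g=e^{ix\cdot\xi}Q(\xi)^{-1}z$. We have $|\partial^\alpha(\zeta_tg)|\le C|\xi|^{|\alpha|-2}$, and every term of $Q(D)$ has order at least two. Thus $|Q(D)(\zeta_tg)|\le C_\rho$, and \eqref{layer} gives
\[
\|\Pi(\chi e^{ix\cdot\xi}z)\|^2\le C_\rho\,k^{d-1}|\xi|^{-1}.
\]
Sum over an orthonormal basis of $\C^\ell$ and integrate over $|\xi|\le\rho$. Since $d\ge2$, this gives $\tr(\Pi\chi E\chi\Pi)\le C_\rho k^{d-1}$. Finally, choose $\rho$ so that the last term in \eqref{K-bound} is at most $\kappa/2$, and apply the min-max principle.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{abstract}]
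Let $a_0=I-2r=(P-I)(P+I)^{-1}$. Then $n_-(a_0)=n_-(P-I)$. The set $\Sigma=\{\det a_0=0\}$ is compact and does not contain $0$. By Euler's identity,
\[
\xi\cdot\nabla a_0(\xi)=4m\,r(\xi)P(\xi)r(\xi)>0\qquad\text{for }\xi\ne0 .
\]
So $a_0$ is microhyperbolic, whatever the multiplicities of $P$ may be. Fix $\psi\in C_0^\infty(\R^d\setminus\{0\})$ with $0\le\psi\le1$ and $\psi=1$ near $\Sigma$. Then fix $\delta\in(0,\frac14)$ such that $4\delta|a_0^{-1}|\le1$ wherever $\psi\ne1$.

By Lemma \ref{rank} and \eqref{PKP}, for each $\kappa>0$ we can write $K=K_1+K_2$ with self-adjoint $K_1,K_2$, where
\[
\operatorname{rank}K_1\le C_\kappa k^{d-1},\qquad|\langle K_2u,u\rangle|\le\kappa\|\Pi u\|^2 .
\]
We take $\kappa=\delta/(2C_\psi)$. Lemma \ref{localization} then gives
\[
\pm2K_2\le\delta\,T\big((1-\psi)^2\big)+\delta B,\qquad B=\chi\psi(D)w^4\psi(D)\chi ,
\]
and $\|B\|_*\le C\sigma$ by \eqref{b-3}.

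Choose a real $\beta\in C_0^\infty(\R^d)$ such that $\beta=1$ on $\supp\psi$ and $2|(1-\beta)r|\le\delta$. Define
\[
a_\pm=I-2\beta r\pm2\delta(1-\psi)^2I .
\]
Then $a_-\le a_0-\delta(1-\psi)^2$ and $a_+\ge a_0+\delta(1-\psi)^2$. Since $I-2R+2K_1=T(a_0)-2K_2$,
\begin{equation}\label{sandwich}
T(a_-)-\delta B\le I-2R+2K_1\le T(a_+)+\delta B .
\end{equation}

The symbols $a_\pm$ do not depend on $k$, and they equal $(1\pm2\delta)I$ outside a compact set. They coincide with $a_0$ where $\psi=1$, and differ from it by at most $3\delta$ elsewhere. By the choice of $\delta$, they are invertible off $\Sigma$ and satisfy $n_-(a_\pm)=n_-(a_0)$ everywhere. In particular, they are microhyperbolic.

By Theorem \ref{WH-K} and \eqref{layer}, each of the two outer operators in \eqref{sandwich} has $c_P|\Omega|k^d+O(k^{d-1})$ negative eigenvalues. The theorem now follows from \eqref{count}, the min-max principle and the bound on the rank of $K_1$.
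\end{proof}

\section{Rellich-type estimates for translations}

In this section we prove two estimates that imply condition (B). The constants depend only on $\Omega$.

\begin{lemma}\label{H1}
If $u\in H^1(\Omega)$ is extended by zero, then
\[
\|u(\cdot+y)-u\|^2\le C|y|\,\|u\|\,\|u\|_{H^1(\Omega)} .
\]
\end{lemma}

\begin{proof}
It suffices to consider small $|y|$. Let $U$ be the Stein extension of $u$, so that $\|U\|\le C\|u\|$ and $\|U\|_{H^1(\R^d)}\le C\|u\|_{H^1(\Omega)}$. Then
\[
\|u(\cdot+y)-u\|^2\le2\|U(\cdot+y)-U\|^2+2\int_{\dist(x,\partial\Omega)\le|y|}|U|^2\,dx .
\]
The first term is at most $4|y|\,\|U\|\,\|\nabla U\|$. In each Lipschitz chart, the set in the second term meets vertical lines in sets of length at most $C|y|$. On almost every such line, $\sup|U|^2\le2\int|U||\nabla U|$. The second term is therefore at most $C|y|\,\|U\|\,\|\nabla U\|$.
\end{proof}

The next lemma is a scale-invariant relative of Costabel's $H^{1/2}$ estimate \cite{Costabel}. Its proof uses inward translations, as in Savar\'e \cite{Savare}. In any dimension, $\curl u$ denotes here the matrix $(\partial_iu_j-\partial_ju_i)$.

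\begin{lemma}\label{Rellich}
Let $u\in L^2(\R^d;\C^d)$ vanish outside $\Omega$. Suppose that $\curl u\in L^2(\R^d)$ and that the restriction of $\dv u$ to $\Omega$ belongs to $L^2(\Omega)$. Then
\[
\|u(\cdot+y)-u\|^2\le C|y|\,\|u\|\,\big(\|u\|+\|\curl u\|+\|\dv u\|_{L^2(\Omega)}\big).
\]
\end{lemma}

\begin{proof}
Again only small $|y|$ matter. By a smooth partition of unity we may assume that there are an open cone $\Gamma$ and $r_0>0$ such that $\supp u+y\subset\Omega$ for all $y\in\Gamma$ with $0<|y|<r_0$. Fix such a $y$, and let
\[
q(t)=\int_\Omega u(x)\cdot\overline{u(x-ty)}\,dx,\qquad0\le t\le1 .
\]
This function is continuous. We have $u\in H^1_{\rm loc}(\Omega)$, since its curl and divergence are square integrable in $\Omega$. In $H^{-1}(\R^d)$,
\[
\frac d{dt}u_j(x-ty)=-\sum_iy_i(\curl u)_{ij}(x-ty)-\partial_j\big(y\cdot u(x-ty)\big).
\]
For $t>0$ these distributions are compactly supported in $\Omega$, locally uniformly in $t$. We may therefore pair them with $u$ and integrate by parts with no boundary term:
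\[
q'(t)=-\sum_{i,j}\int_\Omega y_iu_j(x)\,\overline{(\curl u)_{ij}(x-ty)}\,dx+\int_\Omega\dv u(x)\;\overline{y\cdot u(x-ty)}\,dx .
\]
Hence
\[
\|u(\cdot-y)-u\|^2=2\Re\big(q(0)-q(1)\big)\le2|y|\,\|u\|\big(\|\curl u\|+\|\dv u\|_{L^2(\Omega)}\big).
\]
Every small vector $y$ is a difference of two vectors of $\Gamma$ of length at most $C|y|$. The general case follows by the triangle inequality.
\end{proof}

\section{Proof of Theorems \ref{main-1}, \ref{main-2} and \ref{main-3}}

\begin{proof}[\bf Proof of Theorem \ref{main-1}]
Condition (A) holds because $C_0^\infty(\Omega;\C^\ell)\subset\cV$. By interpolation, Young's inequality and \eqref{coercive}, for large $k$ and $u\in\cV$,
\[
\|u\|\,\|u\|_{H^1(\Omega)}\le C\|u\|^{2-1/m}\|u\|_{H^m(\Omega)}^{1/m}\le Ck\big(\|u\|^2+k^{-2m}h[u]\big).
\]
Lemma \ref{H1} now gives (B), and Theorem \ref{abstract} applies.
\end{proof}

For the remaining two theorems we adjoin the gradient fields, a device that is classical for Maxwell's equations. Let $\varphi_j$ be an orthonormal basis of eigenfunctions of the Dirichlet Laplacian, with eigenvalues $\lambda_j$. The fields $\lambda_j^{-1/2}\nabla\varphi_j$ form an orthonormal basis of $\cH_2=\nabla H_0^1(\Omega)$. Define a self-adjoint operator $H_2$ in $\cH_2$ by $H_2\nabla\varphi_j=\lambda_j\nabla\varphi_j$. The scalar case of Theorem \ref{main-1} gives
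\begin{equation}\label{gradient}
N(\lambda;H_2)=(2\pi)^{-d}\omega_d|\Omega|\lambda^{d/2}+O\big(\lambda^{(d-1)/2}\big).
\end{equation}
We shall use three properties of this operator.
\begin{itemize}
\item The space $\cH_2$ is orthogonal to every divergence-free field in $L^2(\Omega;\C^d)$.
\item If $g\in C_0^\infty(\Omega)$, then $H_2\nabla g=-\nabla\Delta g$.
\item $H_2$ satisfies (B) with $m=1$. Indeed, its form is $\|\dv u\|_{L^2(\Omega)}^2$, and elements of $\cH_2$ are curl-free in $\R^d$, so Lemma \ref{Rellich} applies.
\end{itemize}
Note also that (B) is preserved under orthogonal sums of two operators, and that for $\varphi\in C_0^\infty(\Omega;\C^d)$,
\begin{equation}\label{split}
\Delta\varphi=(\Delta\varphi-\nabla\dv\varphi)+\nabla\dv\varphi .
\end{equation}
Both terms in \eqref{split} are smooth and compactly supported, and the first is divergence-free.

\begin{proof}[\bf Proof of Theorem \ref{main-2}]
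Let $L$ be a positive definite matrix. The change of variables $x=Lx'$, $u'(x')=Lu(x)$ gives a problem of the same type with the same eigenvalues. It replaces $\varepsilon$ by $(\det L)L^{-1}\varepsilon L^{-1}$, transforms $\mu$ in the same way, and preserves the phase-space volume $c_M|\Omega|$. Choosing $L=(\det\varepsilon)^{-1/2}\varepsilon^{1/2}$, we may assume that $\varepsilon=I$.

Let $H_1$ be the operator in $\cH_2^\perp$ defined by the form $\int_\Omega\mu^{-1}\curl u\cdot\overline{\curl u}$ on $H_0(\curl;\Omega)\cap\cH_2^\perp$. Then $N_M(\lambda)=N(\lambda;H_1)$. The zero extension of a field in $H_0(\curl;\Omega)$ has its curl in $L^2(\R^3)$. Thus $H_1$ satisfies (B), by Lemma \ref{Rellich}. By \eqref{split}, the operator $H_1\oplus H_2$ satisfies (A) with the positive symbol
\[
P(\xi)v=-\xi\times\mu^{-1}(\xi\times v)+(\xi\cdot v)\,\xi .
\]
The eigenvalues of $P(\xi)$ are $|\xi|^2$ and the two nonzero eigenvalues of the Maxwell symbol. Hence $c_P=c_M+(2\pi)^{-3}\omega_3$. We apply Theorem \ref{abstract} and subtract \eqref{gradient}.
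\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main-3}]
The operator $S$ acts in the $L^2$ closure of $\{u\in\cV:\dv u=0\}$, which is orthogonal to $\cH_2$. It satisfies (B), by Korn's second inequality and Lemma \ref{H1}. Every divergence-free $v\in C_0^\infty(\Omega;\C^d)$ lies in the domain of $S$, with $Sv=-\Delta v$. By \eqref{split}, the operator $S\oplus H_2$ satisfies (A) with $P(\xi)=|\xi|^2I$. For this symbol $c_P=d\,(2\pi)^{-d}\omega_d$. We apply Theorem \ref{abstract} and subtract \eqref{gradient}.
\end{proof}

\begin{remark}\label{composite}
The argument also covers composite bodies. Suppose that, up to a null set, $\Omega$ is a finite disjoint union of Lipschitz domains $\Omega_j$. Let the coefficients in \eqref{form} be constant on each $\Omega_j$, with symbol $P_j$ satisfying \eqref{symbol}, and assume \eqref{coercive}. Then \eqref{Weyl} holds with $\sum_jc_{P_j}|\Omega_j|$ in place of $c_P|\Omega|$.

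To see this, define $\chi_j$, $T_j$, $r_j$ and $\Pi_j$ for each $k\Omega_j$ as in Section 5. Put $K=R-\bigoplus_jT_j(r_j)$ and $\Pi=\bigoplus_j\Pi_j$. Condition (B) and identity \eqref{PKP} hold as before. The right side of \eqref{K-bound} acquires the extra term $\sum_j\Pi_j\chi_jE\chi_j\Pi_j$, which has the same trace as $\Pi\chi E\chi\Pi$, so Lemma \ref{rank} remains valid. Lemma \ref{localization} applies to each $\Pi_j$. The outer operators in \eqref{sandwich} become direct sums, and Theorem \ref{WH-K} applies to each summand.
\end{remark}

\end{document}
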